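# One ordering for every cost: polylogarithmic approximation of chordal completion and Cholesky work on all graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known approximation ratios for the number of nonzeros and the number of operations in sparse Cholesky factorization are polylogarithmic for graphs of bounded degree, but polynomial in general. We remove the dependence on the degree. For every graph of treewidth τ−1, we compute in polynomial time one elimination ordering that is within O(log² 2τ) of optimal for nonzeros and within O(log³ 2τ) of optimal for operations. For Minimum Fill-In, where only added edges count, we obtain ratio O(d log 2d + log²(2·OPT)) on d-degenerate graphs. On graphs excluding a fixed minor, we obtain constant ratios for all three problems.

## 1. Introduction

Let G=(V,E) have n≥2 vertices, m edges and maximum degree Δ, and put τ=tw(G)+1. Logarithms are base 2.

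Eliminate the vertices in an order π, each time making the remaining neighbours of the eliminated vertex a clique. The original and added edges form a chordal graph G_π. The *column count* c_π(v) is one plus the number of later neighbours of v in G_π. There are three classical objectives.

- **Chordal completion:** minimize |E(G_π)|, or the number Σ_v c_π(v)=n+|E(G_π)| of nonzeros in the Cholesky factor.
- **Operation count:** minimize Σ_v c_π(v)².
- **Minimum Fill-In:** minimize |E(G_π)|−m. We write φ for the optimum.

All three are NP-hard [22, 17].

### Previous results

Gilbert [13] showed that every bounded-degree graph has a nested dissection ordering within O(log n) of the minimum completion size. Agrawal, Klein and Ravi [2] gave the first approximation algorithm, and Natanzon, Shamir and Sharan [18] gave the first one for added edges. The table lists the best published guarantees known to me; see also the account in [9].

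| Problem | Previous ratio | This paper |
|---|---|---|
| Chordal completion | O(√Δ log⁴ n) and O(m^{1/4} log^{3.5} n) [2] | O(log² 2τ) |
| Operation count | O(Δ log⁶ n) [2] | O(log³ 2τ) |
| Minimum Fill-In | 8φ and O(Δ^{2.5} log⁴(φΔ)) [18] | O(d log 2d + log² 2φ), where d≤Δ is the degeneracy |
| Planar graphs | O(log n) for chordal completion, from [16] | O(1) for all three problems |

Later separator algorithms [11] lower the powers of log n in the earlier bounds but leave their polynomial factors. A constant ratio for chordal completion on general graphs would refute the Small Set Expansion hypothesis [21]. For treewidth, every constant ratio is now known to be NP-hard [7].

### New results

Luce and Ng [17] observed that nonzeros, operations and treewidth correspond to the 1-, 2- and ∞-norms of the single vector c_π. They proved that no two of these can be minimized simultaneously in general. We approximate the whole vector. Define its tail counts

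$$n_\pi(t)=|\{v: c_\pi(v)>t\}|.$$

A norm is *symmetric* if it is invariant under permutations and sign changes of the coordinates.

**Theorem 1.** There are an absolute constant C and a deterministic polynomial-time algorithm that, given any graph G, outputs an ordering π with

$$n_\pi(Ck\log 2k)\le C\log(2k)\,n_\sigma(k)$$

for every ordering σ and every integer k≥1. This one ordering approximates

1. chordal completion, and every symmetric norm of the column counts, within O(log² 2τ);
2. the operation count within O(log³ 2τ);
3. the elimination tree height within O(log 2τ · log n).

Item 3 shows that the O(log² n) height guarantee of [2] is retained. For height alone, ratio O(log n) is known [4].

**Theorem 2.** On non-chordal d-degenerate graphs, Minimum Fill-In has a deterministic polynomial-time O(d log 2d + log² 2φ)-approximation.

**Theorem 3.** For each fixed h, chordal completion, operation count and Minimum Fill-In have randomized polynomial-time constant-factor approximations on K_h-minor-free graphs.

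**Theorem 4.** Every graph has an ordering that is within an absolute constant factor of optimal for all symmetric norms of the column counts simultaneously.

Theorem 2 gives a polylogarithmic ratio whenever the degeneracy is polylogarithmic. I do not obtain a polylogarithmic ratio for the added-edges objective on all graphs.

### Method

For each scale k we compute a small *skeleton*: a vertex set whose removal leaves components of small treewidth and with few neighbours. We then merge the skeletons of all scales, losing only a constant factor in total.

Skeletons are a form of protrusion decomposition, and we use the standard closure under lowest common ancestors [12]. The iterative shrinking in Section 6 follows Gupta, Lee, Li, Manurangsi and Włodarczyk [14]. Their treewidth-deletion algorithm takes time exponential in k, whereas we need polynomial time and must also control neighbourhoods. Section 5 extends a linear program of Lee [15] and uses the rounding of [8, 10].

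## 2. Preliminaries

For D⊆V, let N(D) be the set of neighbours of D outside D, and let N[D]=D∪N(D).

A *W-decomposition* is a tree decomposition whose bags have at most W vertices. Decompositions are rooted. We keep their size polynomial by contracting redundant tree edges. The *top node* of a vertex is the highest node whose bag contains it. If D is connected, the nodes whose bags meet D form a subtree T_D, and the bags of T_D cover N[D].

Let D_π(v) be the component containing v in the subgraph induced by v and the earlier vertices. The later neighbours of v in G_π are exactly N(D_π(v)) [20], so

$$c_\pi(v)=1+|N(D_\pi(v))|.$$

The descendants of v in the elimination tree, including v, are the vertices of D_π(v). The minimum over π of max_v c_π(v) is τ, and every elimination tree has height at least τ.

**Bottom-up orderings.** Given a W-decomposition of depth t, order the vertices by non-increasing depth of their top nodes. All top nodes of D_π(v) then lie at or below the top node of v, and N(D_π(v)) lies in that node's bag. Hence all column counts are at most W, and the height is at most W(t+1).

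We use four published results.

**(F1)** In a graph of treewidth t−1, an O(t log 2t)-decomposition can be found in deterministic polynomial time [3]. If the graph is K_h-minor-free, an O_h(t)-decomposition can be found in polynomial time [11].

**(F2)** A W-decomposition can be converted in polynomial time into a 3W-decomposition of depth O(log n) [6].

**(F3)** For each h there are constants a,γ₀>0 with the following property [1]. Given a K_h-minor-free graph with nonnegative edge lengths and a number L>0, one can sample in polynomial time a partition into clusters of shortest-path diameter at most L. For every γ≤γ₀, each ball of radius γL is split with probability at most aγ. Distances are measured in the whole graph.

**(F4)** Given a chordal supergraph of a graph J, one can find inside it an inclusion-minimal chordal supergraph of J in polynomial time [20]. Each edge added in a minimal chordal supergraph joins two vertices of a minimal separator of J [19].

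A *hole* is an induced cycle of length at least four. Both ends of an added edge in (F4) lie on a hole of J: join them by shortest paths through two full components of the separator.

## 3. A lower bound at each scale

Call X⊆V *k-exceptional* if G has a tree decomposition in which every bag with more than k vertices is contained in X. Let x(k) be the minimum size of such a set. The function x is non-increasing, and x(k)=0 for k≥τ.

If H is a chordal supergraph of G, a clique tree of H shows that the union of the cliques of H with more than k vertices is k-exceptional.

**Lemma 5.** For every ordering σ and integer k≥1, we have x(2k)≤2n_σ(k).

*Proof.* Let X be the union of the cliques of G_σ with more than 2k vertices, and let P={v : c_σ(v)>k}. In any clique of G_σ, all vertices except possibly the last k belong to P.

Each vertex of X∖P therefore has at least k earlier neighbours in P. Each vertex of P has at most k later neighbours outside P, because its later neighbours form a clique. Double counting gives k|X∖P|≤k|P|. Thus x(2k)≤|X|≤2|P|. ∎

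## 4. Splitting a tree decomposition

Let T be a rooted tree, and let A be a set of nodes closed under lowest common ancestors. Call the components of T−A *regions*. A region is adjacent to at most two nodes of A. At most one lies above it, and two below it would have their lowest common ancestor inside it.

Fix q>0, start with A=∅, and suppose that tokens are placed on nodes over time. The *splitting procedure* repeats the following step whenever a region holds L>q tokens.

> Choose a node t of the region whose removal leaves pieces with at most L/2 tokens each. Add t to A and restore closure.

Such a node t exists: take a weighted centroid. Restoring closure needs at most one further node, namely the deepest of the nodes lca(t,a) with a in the old set A. Indeed, if a₀ attains it, then every different lca(t,a) equals lca(a₀,a), which is already in A.

**Lemma 6.** If M tokens have been placed so far, then |A|≤4M/q.

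*Proof.* Consider the sum, over all regions, of max(0, number of tokens − q/2). A new token raises it by at most 1, and subdividing a region never raises it.

A region about to be split contributes L−q/2. If at least two of its pieces have more than q/2 tokens, the pieces contribute at most L−q. Otherwise they contribute at most L/2−q/2. In both cases the sum drops by at least q/2. There are therefore at most 2M/q steps, each adding at most two nodes. ∎

**Lemma 7.** Suppose we are given a decomposition witnessing that X is k-exceptional, a set R⊆V, and q>0. We can find in polynomial time a set Z with |Z|≤4k|R∪X|/q such that every component D of G−X−Z satisfies

$$|N[D]\cap(R\cup X\cup Z)|\le q+2k.$$

*Proof.* Put a token on the top node of each vertex of R∪X and run the splitting procedure. Let Z be the union of bag(a)∖X over a∈A. Each of these sets has at most k vertices, so Lemma 6 bounds |Z|.

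The bags of A lie in X∪Z. Hence T_D avoids A and lies in one region. No bag of T_D is contained in X, so each has at most k vertices.

Let u∈N[D]∩(R∪X∪Z). It occurs in a bag of T_D. If it occurs in no bag of A, then u∈R∪X and its token lies in the region. There are at most q such vertices. Otherwise u occurs at one of the at most two nodes a∈A adjacent to the region, and hence at the node of T_D nearest to a. There are at most 2k such vertices. ∎

**Corollary 8.** Given a W-decomposition of G−B and a set R⊆V∖B, we can find R⁺ with R⊆R⁺⊆V∖B and |R⁺|≤5|R| such that every component of G−B−R⁺ has at most 3W neighbours outside B.

*Proof.* Apply Lemma 7 to G−B with X=∅ and k=q=W, and put R⁺=R∪Z. ∎

## 5. A partitioning routine

Let B and R be disjoint vertex sets, and let K≥1 be an integer. Call Z⊆V∖B *K-good for (B,R)* if every component D of G−B−Z that meets R satisfies

$$|D\cap R|+|N(D)\cap B|\le K.$$

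The set Z may contain vertices of R. Let z* be the minimum size of a K-good set.

**Lemma 9.** A 2K-good set of size at most 8(1+ln 3K)z* can be found in deterministic polynomial time. On K_h-minor-free graphs, a 2K-good set of size O_h(z*) can be found in randomized polynomial time.

*Proof.* Give each v∉B a length y_v≥0, and put y_v=0 for v∈B. For r∈R and u∈V, let dist(r,u) be the minimum length of an r–u path whose vertices, except possibly u, lie outside B. The length of a path is the sum over all its vertices, including both ends. Minimize Σ_v y_v subject to

$$\sum_{u\in R\cup B}\max\{0,\,1-\operatorname{dist}(r,u)\}\le K\qquad(r\in R).\tag{1}$$

This is a linear program of polynomial size. To write it, introduce variables δ_{ru}∈[0,1] with constraints

- δ_{rr}≤y_r;
- δ_{rv}≤δ_{ru}+y_v whenever uv∈E and u∉B;
- Σ_{u∈R∪B}(1−δ_{ru})≤K.

The largest values allowed by the first two constraints are δ_{ru}=min(1,dist(r,u)).

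The indicator of a K-good set satisfies (1), so an optimal solution has Σ_v y_v≤z*. Moreover, (1) implies

$$|\{u\in R\cup B:\operatorname{dist}(r,u)\le\rho\}|\le\frac K{1-\rho}\qquad(r\in R,\ 0\le\rho<1).\tag{2}$$

It suffices to find Z such that every component D of G−B−Z that meets R lies within distance 1/2 of some r∈R. The vertices of N(D)∩B then lie within the same distance, and (2) shows that Z is 2K-good.

*General graphs.* Put all vertices with y_v>1/8 into Z. Choose ρ uniformly from [1/8,1/4] and, independently, a uniformly random order of R. Say that r *reaches* v if dist(r,v)−y_v≤ρ. For each remaining vertex v∉B that is reached, let f(v) be the first r that reaches it. Put v into Z if dist(f(v),v)>ρ.

Suppose u,v∉B∪Z are adjacent and f(u) is defined. Then dist(f(u),u)≤ρ, so f(u) reaches v. Thus f(v) is defined and is no later than f(u). By symmetry, f(u)=f(v). Every vertex of R reaches itself. Hence f is defined and constant on each component that meets R, and that component lies within distance 1/4 of the common value.

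Now fix v∉B with y_v≤1/8. Any two vertices of R that can reach v are at distance at most 1/4+1/4+y_v≤5/8. By (2) there are at most 3K of them. List them as r₁,r₂,… by non-decreasing distance to v.

For r_j to put v into Z, the radius ρ must lie in an interval of length y_v, and r_j must precede r₁,…,r_{j−1}. This has probability at most 8y_v/j. Therefore

$$\Pr[v\in Z]\le 8(1+\ln 3K)\,y_v.$$

This bound also holds when y_v>1/8. Summing over v bounds the expected size of Z.

To derandomize, try all O(n²) combinatorially distinct radii and fix the order by conditional expectations. Given a radius and a prefix of the order, the probability that v∈Z is 0, 1, or a ratio of two easily computed counts.

*Minor-free graphs.* We may assume h≥3. Subdivide every edge uv of G−B, giving the half at u length y_u/2 and the half at v length y_v/2. The resulting graph is still K_h-minor-free. Apply (F3) with L=1/4. Put v into Z if y_v>min(1/4,γ₀/2), or if the ball of radius y_v/2 around v is split. Then Pr[v∈Z]=O_h(y_v).

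Adjacent vertices outside B∪Z lie in the same cluster, because both of their balls contain the subdividing vertex. So any r∈R and u in the same component of G−B−Z satisfy dist(r,u)≤1/4+(y_r+y_u)/2≤1/2. Repeating the experiment and keeping the smallest set gives the size bound with exponentially small failure probability. ∎

### The loss function λ

We treat all settings together. Let λ(k) be a non-decreasing function with positive integer values for which the following two routines are available on G.

- **Partition.** For K=10λ(k)k and any (B,R), return a 2K-good set of size at most λ(k)z*.
- **Test.** Given an induced subgraph, either return a λ(k)k-decomposition, or correctly report that it has no 2k-decomposition.

By Lemma 9 and (F1), we may take

- λ(k)=⌈C₀ log 2k⌉ for a large absolute constant C₀, in deterministic polynomial time;
- λ(k)=O_h(1) on K_h-minor-free graphs, in randomized polynomial time;
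- λ(k)=2 with unlimited time, by solving both problems exactly.

Everything below takes polynomial time and makes polynomially many calls to these routines.

## 6. Solving one scale

A set S⊆V is a *W-skeleton* if G−S has a W-decomposition and every component of G−S has at most W neighbours. We always compute the decomposition together with the skeleton.

**Proposition 10.** For every integer k≥1, we can compute a 23λ(k)k-skeleton of size at most 300λ(k)x(k).

*Proof.* Write λ=λ(k), x=x(k) and K=10λk. Let X be a k-exceptional set of size x. It is used only in the analysis. Note that G−X has a k-decomposition.

Let B and R be any disjoint sets. Apply Lemma 7 to X and B∪R with q=8λk, and call the resulting set Z₀. Each component of G−B−X−Z₀ lies in a component of G−X−Z₀, and q+2k≤K. Hence (X∪Z₀)∖B is K-good for (B,R). Its size is at most x+(|B|+|R|+x)/(2λ). It follows that Partition, called on (B,R), returns a 2K-good set of size at most

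$$2\lambda x+\tfrac12(|B|+|R|).\tag{3}$$

**Step 1: reduce the treewidth.** We maintain a set B and a λk-decomposition of G−B, starting with B=V.

Call Partition on (∅,B), obtaining Z with |Z|≤2λx+|B|/2. Each component of G−Z contains at most 20λk vertices of B. Restrict the current decomposition to that component and add these vertices to every bag. Joining the resulting trees gives a 21λk-decomposition of G−Z.

We now restore the bag size to λk. Start with Z′=∅ and process the nodes of this decomposition in postorder. At node t, let Q_t be the set of vertices that occur at or below t and have not yet been *retired*. Run Test on G[Q_t]. If it reports that there is no 2k-decomposition, add bag(t) to Z′ and retire all of Q_t.

Each retired set Q_t contains more than k vertices of X. Otherwise, adding Q_t∩X to every bag of a k-decomposition of G[Q_t∖X] would give a 2k-decomposition. The retired sets are disjoint, so

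$$|Z'|\le (x/k)\cdot21\lambda k=21\lambda x.$$

Let D be a component of G−Z−Z′, and let t be the highest node of T_D. Suppose a vertex of D is retired at a node s. Then T_D meets the subtree rooted at s. It avoids s itself, since bag(s)⊆Z′. So t is a proper descendant of s and is processed before s.

Consequently D⊆Q_t, and Test returned a decomposition at t. Restricting these decompositions to the components gives a λk-decomposition of G−Z−Z′.

The set Z∪Z′ has size at most 23λx+|B|/2. If it is smaller than B, replace B by it and repeat. Otherwise stop. After at most n+1 rounds we have

$$|B|\le46\lambda x.$$

**Step 2: reduce the number of neighbours in B.** Fix B. We maintain a set R⊆V∖B such that every component of G−B−R has at most 2K neighbours in B. Start with R=V∖B.

Call Partition on (B,R), obtaining R′. A component of G−B−R′ that meets R has at most 2K neighbours in B, because R′ is 2K-good. A component that misses R lies inside a component of G−B−R, so it obeys the same bound. Thus R′ satisfies the invariant.

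By (3), |R′|≤25λx+|R|/2. Replace R by R′ and repeat for as long as the size decreases. At the end,

$$|R|\le50\lambda x.$$

**Step 3: reduce the number of other neighbours.** Apply Corollary 8 to R and the λk-decomposition of G−B. Put S=B∪R⁺. Then |S|≤296λx, and G−S has a λk-decomposition. Every component of G−S has at most 20λk neighbours in B and at most 3λk other neighbours. ∎

## 7. Merging the scales

Skeletons for different scales need not be nested. Also, eliminating the vertices outside one skeleton creates cliques that may destroy the decomposition for the next. We resolve both problems by splitting two consecutive decompositions at the same time.

**Proposition 11.** For 0≤i≤ℓ, let S_i be a W_i-skeleton, where W_{i+1}≥2W_i and S_ℓ=∅. We can compute an ordering π with the following properties.

(a) n_π(69W_i)≤16|S_i| for every i.

(b) A final segment Y of π, which we also compute, contains S₀ and satisfies

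$$\sum_{v\in Y}c_\pi(v)\le1104\sum_{i<\ell}W_{i+1}|S_i|.$$

(c) The elimination tree has height O(W_s log n), where s is the first index with S_s=∅.

*Proof.* **Selecting scales.** Put i₀=0. While S_{i_j} is nonempty, let i_{j+1} be the first index i>i_j with |S_i|≤|S_{i_j}|/4. The process ends at some i_p=s.

Write P_j=S_{i_j} and w_j=W_{i_j}, and let T_j be the w_j-decomposition of G−P_j. By construction,

$$|P_j|\le4|S_i|\quad\text{when }j\text{ is the largest index with }i_j\le i.\tag{4}$$

**Building nested sets.** We construct Y₀⊇Y₁⊇…⊇Y_p=∅ with P_j⊆Y_j, in order of decreasing j.

For j<p, initialize Y_j=P_j∪Y_{j+1}. Run fresh splitting procedures on T_j and T_{j+1} together, with thresholds 16w_j and 16w_{j+1} respectively. Each vertex of Y_j has a token on its top node in each of the two trees in which it occurs. Whenever a node is selected in either tree, add its bag to Y_j and place the tokens of the new vertices. Stop when no region of either tree exceeds its threshold. Each step selects a new node, so the process takes polynomial time.

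By Lemma 6, the selected bags of each tree contain at most |Y_j|/4 vertices in total, where Y_j now denotes the final set. Hence |Y_j|≤2(|P_j|+|Y_{j+1}|). Since |P_{j+1}|≤|P_j|/4, induction gives

$$|Y_j|\le4|P_j|.\tag{5}$$

*Claim.* Let j<p and r∈{j,j+1}. Then G−P_r has a tree decomposition in which

- each bag contains at most 17w_r vertices of Y_j;
- for each component D of G−Y_j, some bag contains N[D]∖P_r.

To prove the claim, contract each final region of T_r to one node, taking the union of its bags. A vertex of Y_j in this union either has its token in the region or belongs to the bag of the selected node immediately above the region. There are at most 16w_r+w_r such vertices. The bags of selected nodes have size at most w_r.

A component D of G−Y_j avoids P_r and all selected bags. The nodes whose bags meet D therefore lie in one region, and their bags cover N[D]∖P_r. This proves the claim.

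Take r=j. A component D of G−Y_j has at most 17w_j neighbours outside P_j. It lies in a component of G−P_j, so it has at most w_j neighbours in P_j. Thus

$$|N(D)|\le18w_j\quad\text{for every component }D\text{ of }G-Y_j.\tag{6}$$

This holds trivially for j=p as well.

**Ordering the layers.** Put L₀=V∖Y₀ and L_j=Y_{j−1}∖Y_j for 1≤j≤p. Let J₀=G[L₀]. For j≥1, obtain J_j from G[L_j] by making N(D)∩L_j a clique for every component D of G−Y_{j−1}.

Each J_j has a 17w_j-decomposition. For j=0, restrict T₀ to L₀. For j≥1, take the decomposition of G−P_j that the claim provides for Y_{j−1}, and restrict it to L_j.

Apply (F2), and let π_j be a bottom-up ordering of the result. As an ordering of J_j, it has column counts at most 51w_j and height O(w_j log n). Let π be the concatenation π₀π₁…π_p.

Fix v∈L_j. Consider a path that starts at v, ends in L_j, and has all internal vertices earlier than v. Each excursion of this path into earlier layers stays in one component of G−Y_{j−1}, so it can be replaced by an edge of J_j. Hence

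$$D_\pi(v)\cap L_j\subseteq D_{\pi_j}(v),\qquad N(D_\pi(v))\cap L_j\subseteq N_{J_j}(D_{\pi_j}(v)),\tag{7}$$

where the right-hand sides are taken in J_j. All other neighbours of D_π(v) lie in Y_j. Since D_π(v) lies in one component of G−Y_j, (6) and (7) give

$$c_\pi(v)\le51w_j+18w_j=69w_j.$$

For (a), choose j as in (4). Every vertex outside Y_j has column count at most 69w_j≤69W_i, and |Y_j|≤16|S_i| by (4) and (5).

For (b), take Y=Y₀. For j≥1 put i=i_j−1. Then |L_j|≤4|P_{j−1}|≤16|S_i|, so L_j contributes at most 69·16·W_{i+1}|S_i|. Different layers use different indices i.

For (c), the first inclusion in (7) shows that a chain in the elimination tree has O(w_j log n) vertices in L_j. Finally, Σ_j w_j≤2W_s. ∎

## 8. Tail counts and norms

Let ℓ=⌈log n⌉+2. For 0≤i≤ℓ, apply Proposition 10 with k=2^i, obtaining a W_i-skeleton S_i with W_i=23λ(2^i)2^i. We have S_i=∅ whenever 2^i≥τ. Let π be the ordering from Proposition 11.

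Let σ be any ordering and let 1≤k≤n. Choose i with 2k≤2^i<4k. Then 69W_i≤6348λ(4k)k. By Lemma 5,

$$16|S_i|\le4800\lambda(4k)\,x(2k)\le9600\lambda(4k)\,n_\sigma(k).$$

Proposition 11(a) therefore gives

$$n_\pi\bigl(10^4\lambda(4k)\,k\bigr)\le10^4\lambda(4k)\,n_\sigma(k).\tag{8}$$

For k>n this is trivial. With λ(k)=O(log 2k), it is the inequality of Theorem 1.

Put α=10⁴λ(4τ). Applying (8) with k=τ to a treewidth-optimal ordering gives n_π(ατ)=0. Together with (8) for k≤τ, this yields

$$n_\pi(\alpha k)\le\alpha\,n_\sigma(k)\qquad\text{for all }\sigma\text{ and all integers }k\ge1.$$

Let a₁≥a₂≥… and b₁≥b₂≥… be the sorted column counts of π and σ. For k=b_i we have n_σ(k)≤i−1, so at most α(i−1) entries of a exceed αb_i. Equivalently,

$$a_t\le\alpha\,b_{\lceil t/\alpha\rceil}\qquad\text{for all }t.$$

Split a into α vectors according to the residue of t modulo α. After a permutation of coordinates, each is at most αb coordinatewise. Symmetric norms are monotone on nonnegative vectors. So every symmetric norm satisfies the first inequality below, and summing squares gives the second:

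$$\|c_\pi\|\le\alpha^2\|c_\sigma\|,\qquad\sum_vc_\pi(v)^2\le\alpha^3\sum_vc_\sigma(v)^2.\tag{9}$$

Isolated vertices do not affect the tail counts for k≥1, so the same argument applies with them omitted. There are at most 2m other vertices. Hence

$$|E(G_\pi)|\le\alpha^2\bigl(2m+|E(G_\sigma)|\bigr)\le3\alpha^2|E(G_\sigma)|.\tag{10}$$

By Proposition 11(c), the height is O(λ(2τ)τ log n), while every ordering has height at least τ.

Taking λ(k)=O(log 2k) proves **Theorem 1**. Taking λ=2 proves **Theorem 4**. Taking λ=O_h(1) proves **Theorem 3** for chordal completion and operation count. ∎

## 9. Counting only the added edges

Inequality (10) does not suffice for Minimum Fill-In, because φ may be much smaller than m. We will confine all added edges to the segment Y of Proposition 11(b).

A *hole cover* is a vertex set containing an end of every edge that lies on a hole. The next lemma is closely related to the recognition of chordal probe graphs [5].

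**Lemma 12.** Suppose that a final segment Y of π is a hole cover. Then we can compute a chordal graph H with G⊆H⊆G_π all of whose added edges have both ends in Y. In particular, H has at most Σ_{v∈Y}c_π(v) added edges.

*Proof.* Let F consist of the pairs ab such that a,w,b are consecutive on a hole of G for some w∉Y. Equivalently, a and b are nonadjacent neighbours of some w∉Y and are joined by a path with interior outside N[w]. So F can be computed in polynomial time.

Since Y is a hole cover, a,b∈Y. Since w is eliminated before both, ab is an edge of G_π. Thus G+F⊆G_π.

We claim that no w∉Y lies on a hole of G+F. Suppose that w does, with neighbours a and b on the hole. The vertex w has the same neighbourhood in G and G+F. The rest of the hole is an a–b path P with nonempty interior outside N[w].

Consider an edge pq∈F of P, named so that p∉N[w]. It arises from a hole of G that consists of a vertex w′∉Y and a p–q path Q. We have w′≠w, since w′ is adjacent to p. There are two cases.

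- If w′∉N(w), replace pq by the path p,w′,q.
- If w′∈N(w), then the interior of Q avoids N[w]. Otherwise, let r be the first vertex of N[w] on Q, starting from p. It is an interior vertex, and w,w′,p,…,r is a hole of G. Its edge ww′ has no end in Y, which is impossible. So we may replace pq by Q.

These replacements give an a–b walk in G with interior outside N[w]. Hence ab∈F, contradicting the choice of the hole. This proves the claim.

Use (F4) to find a minimal chordal supergraph H of G+F inside G_π. The ends of each edge that H adds to G+F lie on holes of G+F. By the claim, they belong to Y. ∎

**Proof of Theorem 2 and the rest of Theorem 3.** If G is chordal, add nothing. Otherwise let H* be an optimal chordal supergraph, with φ≥1 added edges.

*A small hole cover.* An edge uv lies on a hole exactly when G−(N[u]∩N[v]) has a path from N(u)∖N[v] to N(v)∖N[u]. So these edges can be listed in polynomial time.

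Suppose uv lies on a hole C of G. A shortest cycle through uv in H*[V(C)] is a triangle, and one of its other two edges is an added edge. The at most 2φ ends of added edges therefore form a hole cover. Taking the ends of a maximal matching among the listed edges, we obtain a hole cover X with |X|≤4φ.

*The large scales are paid for by φ.* Put k_i=4d·2^i. Let U_i be the union of the cliques of H* with more than k_i vertices, and let μ be the number of edges of H*[U₀].

Every vertex of U₀ has degree at least 4d in H*[U₀], so μ≥2d|U₀|. By degeneracy, μ≤d|U₀|+φ. Thus μ≤2φ.

Every vertex of U_i has degree at least k_i in H*[U₀]. Summing a geometric series at each vertex gives

$$\sum_i k_i\,x(k_i)\le\sum_i k_i|U_i|\le4\mu\le8\varphi.\tag{11}$$

*The algorithm.* Choose ℓ≥1 minimal with k_ℓ≥n. For 0≤i≤ℓ, compute a skeleton S_i for k_i by Proposition 10. Use Corollary 8 to replace S₀ by S₀∪(X∖S₀)⁺. This adds at most 20φ vertices and multiplies the skeleton parameter by at most four. Now X⊆S₀, and each S_i is a W_i-skeleton for W_i=92λ(k_i)k_i.

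Apply Proposition 11. Its final segment Y contains X, so Y is a hole cover. By Lemma 12 and Proposition 11(b), we obtain a chordal supergraph whose number of added edges is

$$O\Bigl(W_1\varphi+\sum_{i<\ell}\lambda(k_{i+1})^2\,k_i\,x(k_i)\Bigr).$$

Only terms with k_i<τ are nonzero. By (11), the total is

$$O\bigl(d\,\lambda(8d)+\lambda(2\tau)^2\bigr)\cdot\varphi.\tag{12}$$

A clique of H* with more than 4d vertices has at most μ≤2φ edges. Hence τ≤max(4d, 2√φ+1). With λ(k)=O(log 2k), the ratio in (12) is O(d log 2d+log² 2φ). This proves Theorem 2.

On K_h-minor-free graphs both d and λ are O_h(1), so the ratio in (12) is constant. This completes the proof of Theorem 3. ∎
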